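\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\vh}{\mathbf h}
\newcommand{\vq}{\mathbf q}
\newcommand{\vu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}

\title{Quantitative Bounds in the Polynomial Szemer\'edi Theorem:\\
Uniformity in the Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

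\begin{document}
\maketitle

\begin{abstract}
We bound the density of sets lacking the configuration
$x,x+c_1y^k,\dots,x+c_ny^k$, uniformly in all parameters. In particular, the van
der Waerden number of an $n$-term progression with $k$th power common difference
is at most a five-fold exponential of $n^{O_k(1)}$. For squares, Prendiville
conjectured a tower of height $n+5$. When $k=1$ we show that three exponentials
suffice.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Bergelson and Leibman \cite{BL}, a dense subset of a long enough
interval contains any prescribed polynomial progression without constant terms.
Prendiville \cite{Pr} made this quantitative for the homogeneous configurations
\begin{equation}\label{config}
x,\quad x+c_1y^k,\quad\dots,\quad x+c_ny^k\qquad(y\in\Z\setminus\{0\}),
\end{equation}
showing that a subset of $[N]=\{1,\dots,N\}$ which lacks \eqref{config} has size
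$O_{\mathbf c,k}(N(\log\log N)^{-c(n,k)})$. Neither the exponent nor the implied
constant is estimated there. Already for squares, the proof passes through a
Gowers norm whose order is a tower of height about $n$, and it gives no
information until $N$ exceeds such a tower.

We remove this dependence. Write $\exp_j$ and $\log_j$ for the $j$-fold iterates
of $\exp$ and $\log$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let
$n,k,H\geq1$, and let $c_1,\dots,c_n$ be integers of modulus at most $H$. If
$A\subset[N]$ has size $\delta N>0$ and lacks \eqref{config}, then
\[
N\leq\exp_5\Big(\big(2n\log(2H/\delta)\big)^{(Ck)^k}\Big).
\]
Equivalently, for $N\geq\exp_5(1)$ and $c(k)=(Ck)^{-k}$,
\begin{equation}\label{density}
|A|\leq2HN\exp\Big(-\frac{(\log_5N)^{c(k)}}{2n}\Big).
\end{equation}
\end{theorem}

The number of exponentials depends on neither the length nor the degree. As in
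\cite{Pr}, restriction to a line extends the theorem to forms of a common degree
in several variables.

\begin{definition}[Van der Waerden number for $k$th powers]
Let $W_k(n,r)$ be the least $N$ such that every $r$-colouring of $[N]$ has a
monochromatic $n$-term progression whose common difference is a positive $k$th
power.
\end{definition}

Applying Theorem \ref{main} to the largest colour class gives the following.

\begin{corollary}\label{vdw}
For $n,r\geq2$ we have $W_k(n,r)\leq\exp_5\big((2n\log r)^{(Ck)^k}\big)$. In
particular $W_2(n,2)\leq\exp_5(n^C)$.
\end{corollary}

It is conjectured in \cite{Pr} that $W_2(n,2)$ is at most a tower of twos of
height $n+5$. Corollary \ref{vdw} proves this for all large $n$. It uses the same
number of exponentials as Gowers's bound \cite{G01} for ordinary progressions,
\[
W_1(n,2)\leq2\uparrow2\uparrow2\uparrow2\uparrow2\uparrow(n+9).
\]
In that case our argument saves two exponentials.

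\begin{theorem}\label{linear}
Let $N\geq3$. If $A\subset[N]$ has no non-trivial progression of length $n+1$,
then
\[
|A|\leq2N\exp\big(-C^{-n}\sqrt{\log\log N}\big).
\]
In particular $W_1(n,2)\leq\exp_3(Cn)$.
\end{theorem}

The gain in Theorem \ref{main} is uniformity. If the configuration is fixed and
$N$ tends to infinity, then Prendiville's bound eventually overtakes
\eqref{density}. One would like both features at once, namely a saving of
$(\log\log N)^{-c}$ with $1/c$ and the implied constant bounded by towers of
absolute height. We have obtained this only for ordinary progressions.

For polynomial colouring theorems, Walters \cite{Wa} gave Ackermann-type bounds
and Shelah \cite{Sh} gave primitive recursive bounds. We know of no earlier bound
for $W_2(n,2)$ by a tower of fixed height. Density bounds since \cite{Pr} have
concerned a fixed configuration. They include \cite{PP,Pel} for distinct degrees
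and \cite{AS} for multiples of one polynomial; see \cite{KMTT} for a recent
account. For $k=1$ and fixed $n$, Gowers's density bound was improved in
\cite{LSS}, and quasipolynomial bounds are announced in \cite{OAI}. We use none
of these results.

There are two main ingredients. The first replaces van der Corput differencing
by a compression argument which treats all terms of a configuration together. It
combines the sampling idea of Katz and Trevisan \cite{KT} with quadratic Kakeya
sets of the kind used by Green and Ruzsa \cite{GR}. (Dahia \cite{Da} applies
arithmetic Kakeya sets to the different problem of random differences.) The
second is a short proof of a strong local inverse theorem for the Gowers norms,
based on the additive quadruples and Riesz products of \cite{G01}.

\paragraph{Notation.} The letter $C$ denotes a large absolute constant, which may
change between occurrences. \emph{All implied constants are absolute.} We write
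$e(\theta)=e^{2\pi i\theta}$, $S[M]=\{S,2S,\dots,MS\}$, and $\|\theta\|$ for the
distance to $\Z$. Inner products and $L^1$-norms are normalised averages. A
\emph{$k$th power progression} is one whose common difference is a positive $k$th
power.

\section{An outline of the argument}

Consider the configuration $x,x+y^2,\dots,x+ny^2$. If $A$ lacks it, then
$1_A(x)$ can be guessed, with a small advantage, from the bits
\[
1_A\big(x+i(y+t)^2\big)\qquad(1\leq i\leq n).
\]
This holds for every small shift $t$. We let $x$ run through a box in the lattice
generated by the polynomials $(y+t)^2-y^2$. We then choose $t$ as a function of
$x$ so that few bits are consulted in total. Independent bits cannot be guessed
from so little information. Hence $A$ does not look random on the box, whose
members have lower degree in $y$.

To keep the box small we take $t$ to be a subset sum of auxiliary variables
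$q_a$. After $k$ rounds $y$ has disappeared, and we are left with multilinear
polynomials in the $q_a$ (\S\ref{compress}). In \S\ref{vn} we remove these
variables one at a time. A concatenation lemma ensures that each removal
increases the order of the relevant Gowers norm only polynomially.

It remains to show that the dual functions of this norm are nearly constant on
long $k$th power progressions. We study large Fourier coefficients together with
their natural weights. These weights are almost periodic in each variable, and
they remain so after multiplication by a Riesz product. Along an almost period,
a linearity test shows that the frequencies lie on lines (\S\ref{spectrum}). The
argument handles many functions simultaneously at polynomial cost
(\S\ref{inverse}), and so the density increments in \S\ref{iteration} are large.

\section{Differencing by compression}\label{compress}

Fix $F:\Z/N\Z\to[0,1]$ and $\beta\in[0,1]$. Let $x\in\Z/N\Z$ and $y\in[Y]$ be
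uniformly distributed, and let $q_1,\dots,q_m$ be random positive integers. We
assume that these variables are independent and that
\begin{equation}\label{smallq}
q_1+\dots+q_m\leq e^{-m}Y.
\end{equation}
To each polynomial $\lambda\in\Z[y,q_1,\dots,q_m]$ attach a random bit
$X_\lambda$. Conditionally on $x,y,\vq$, these bits are independent, and
$X_\lambda$ has mean $F(x+\lambda(y,\vq))$.

\begin{definition}[Deviation]
For a finite set $\Omega$ of polynomials, $\dev\Omega$ is the total variation
distance between the law of $X_\Omega=(X_\lambda)_{\lambda\in\Omega}$ and the
\emph{product law}, under which the bits are independent with mean $\beta$.
\end{definition}

Adding one polynomial to every member of $\Omega$ does not change the law of
$X_\Omega$. By \eqref{smallq}, adding a subset sum of the $q_a$ to $y$ changes it
by at most $e^{-m}$.

Put $\partial_aP(y)=P(y+q_a)-P(y)$ and $P_S=(\prod_{a\in S}\partial_a)y^k$. This
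vanishes if $|S|>k$. Otherwise its leading term in $y$ is
\[
\frac{k!}{(k-|S|)!}\,y^{k-|S|}\prod_{a\in S}q_a.
\]
Thus the non-zero $P_S$ are linearly independent, and a combination of them is
free of $y$ exactly when it involves only sets of size $k$. Let $\cB_j(\ell)$
consist of the integer combinations
\[
\sum_{S\subset[\ell],\ k-j\leq|S|\leq k}u_SP_S,\qquad|u_S|\leq e^\ell.
\]
For $\ell\geq C$ there are at most $\exp(3\ell^{k+1})$ of these.

\begin{lemma}[Differencing step]\label{step}
Let $1\leq j\leq k$, and let $\ell\geq\max(C,k)$ be an integer with
$\ell^{5k}\leq m$. If $\Omega\subset\cB_j(\ell)$ has $\dev\Omega\geq e^{-\ell}$,
then some $\Omega'\subset\cB_{j-1}(\ell^{5k})$ has
$\dev\Omega'\geq\exp(-\ell^{5k})$.
\end{lemma}

\begin{proof}
Partition $\Omega$ into classes, putting two polynomials together if their
difference is free of $y$. Take an event which attains $\dev\Omega$, and average
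its indicator over the product law one class at a time. One of the resulting
differences has expectation at least $\eps:=\exp(-4\ell^{k+1})$. We thus have a
class $K$ and a $[-1,1]$-valued function $\Phi$ with
\begin{equation}\label{predict}
\E\,\Phi(X_K,X_{\Omega\setminus K})\geq\eps,
\end{equation}
where $\Phi(\cdot,z)$ has mean zero under the product law for every $z$.
Translate so that $0\in K$. The coefficients are now at most $2e^\ell$, and $K$
consists of the members of $\Omega$ which are free of $y$.

Let $b=\lceil5e^\ell\rceil$. To the sets $S\subset[\ell]$ with $k-j\leq|S|<k$
assign distinct values $c_S=1,b,b^2,\dots$. For $\lambda=\sum u_SP_S$ put
$c(\lambda)=\sum_{|S|<k}u_Sc_S$. When $\lambda\in\Omega\setminus K$, this is a
non-zero integer of size $\exp(O(\ell^{k+1}))$. We can therefore find
$r=O(\ell^{k+1})$ odd primes, dividing none of these integers, such that
\begin{equation}\label{primes}
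3|\Omega|(2/3)^r\leq\eps^2/8,
\end{equation}
and whose product $Q$ is $\exp(O(\ell^{2k+2}))$. A quadratic takes
$(p+1)/2\leq2p/3$ values modulo an odd prime $p$. Hence
\begin{equation}\label{kakeya}
\#\{a+c(\lambda)a^2:a\in\Z/Q\Z\}\leq(2/3)^rQ
\qquad(\lambda\in\Omega\setminus K).
\end{equation}

Let $v$ be the number of binary digits of $Q$. For $0\leq t<Q$ with binary
expansion $\sum_{a\leq v}t_a2^{a-1}$, let $\tau_t$ be the substitution
$y\mapsto y+\sum_at_aq_{\ell+a}$. Let $\Lambda$ be the lattice whose basis
consists of the $P_S$ with
\[
S\subset[\ell+v],\qquad S\not\subset[\ell],\qquad k-j<|S|\leq k.
\]
Since $\tau_t=\prod_a(1+t_a\partial_{\ell+a})$, each $\tau_t\lambda-\lambda$ with
$\lambda\in\Omega$ lies in $\Lambda$ and has coordinates at most $2e^\ell$.
Define a homomorphism $\phi:\Lambda\to\Z$ by
$\phi(P_{S\cup\{\ell+a\}})=2^{a-1}c_S$ for $S\subset[\ell]$, and by zero on the
other basis vectors. Then
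\[
\phi(\tau_t\lambda-\lambda)=c(\lambda)t.
\]

Write $\rho$ for the rank of $\Lambda$, and let $U\subset\Lambda$ be the box with
coordinates in $[bQ\rho]$. For $u\in U$ let $t(u)$ be the residue of $\phi(u)^2$
modulo $Q$. The points $u+\tau_{t(u)}\lambda-\lambda$ all lie in one box of side
$bQ(\rho+1)$, which has at most $3|U|$ elements. On this box $\phi$ is
equidistributed modulo $Q$, because it takes the value $1$ on a basis vector. By
\eqref{primes} and \eqref{kakeya}, the set
\[
\Sigma=\{u+\tau_{t(u)}\lambda:u\in U,\ \lambda\in\Omega\setminus K\}
\]
has at most $\eps^2|U|/8$ elements.

Each $\tau_t$ fixes $K$. Hence \eqref{predict} and \eqref{smallq} show that
\[
Z:=\E_{u\in U}\,\Phi\big(X_{u+K},X_{u+\tau_{t(u)}(\Omega\setminus K)}\big)
\]
has expectation at least $0.9\eps$. Let $Z^*\geq Z$ be the maximum of this
average over all $2^{|\Sigma|}$ assignments of the bits in the second arguments.
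It is a $[-1,1]$-valued function of $X_{U+K}$. The sets $u+K$ are disjoint. So
under the product law each assignment gives an average of $|U|$ independent
variables of mean zero, and Hoeffding's bound gives
\[
\E Z^*\leq(2|\Sigma|/|U|)^{1/2}\leq\eps/2.
\]
It follows that $\dev(U+K)\geq\eps/5$. Finally, both $\ell+v$ and $\log(bQ\rho)$
are $O(\ell^{2k+2})$, so we may take $\Omega'=U+K$.
\end{proof}

\section{A uniform von Neumann theorem}\label{vn}

In this section functions map $\Z/N\Z$ to $[-1,1]$. Put
$\Delta_hf(x)=f(x)f(x+h)$ and $\Delta_\vh=\Delta_{h_1}\cdots\Delta_{h_d}$. Given
a list $\cV=(V_1,\dots,V_d)$ of progressions, let $h_i$ be the difference of two
independent uniform elements of $V_i$. Define
\[
\cD_\cV f(x)=\E_\vh\prod_{\omega\in\{0,1\}^d\setminus\{0\}}f(x+\omega\cdot\vh),
\qquad[f]_\cV=\langle f,\cD_\cV f\rangle.
\]
Thus $[f]_\cV$ is the $2^d$th power of a box norm. By Cauchy--Schwarz,
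$[f]_\cV^2\leq[f]_{(\cV,V)}$. When every $V_i$ equals $S[M]$ we write
$[f]_{d,S,M}$ and $\cD_{d,S,M}f$.

The next definition is a version of Tao's uniform almost periodicity \cite{Tao}.

\begin{definition}[Order along a set]
A function $\psi$ has \emph{order $d$ along} $V\subset\Z$, with error $\eps$, if
on $\Z/N\Z\times V^d$ the function $\psi(x+v_1+\dots+v_d)$ is uniformly within
$\eps$ of an average of products $b_1\cdots b_d$. Here each $b_i(x,\mathbf v)$ is
bounded by $1$ and does not depend on $v_i$.
\end{definition}

This property survives translation and averaging. It also survives
multiplication, with errors adding. We use three further facts.
\begin{enumerate}
\item[(O1)] If $V\supset S[M]$, then
$|\langle f,\psi\rangle|\leq[f]_{d,S,M}^{1/2^d}+\eps$. This follows from $d$
applications of Cauchy--Schwarz.
\item[(O2)] $\cD_{d,S,M}f$ has order $d$ along $\{Sv:|v|\leq M'\}$, with error
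$O(dM'/M)$. To see this, replace $\vh$ by $\vh-\mathbf v$ in the definition.
\item[(O3)] If shifts from $V'$ change $\psi$ by at most $\eps'$, then $\psi$ has
order $d$ along $V+V'$, with error $\eps+d\eps'$.
\end{enumerate}

Concatenation theorems originate in \cite{TZ}, and quantitative versions appear
in \cite{PP,KKL}. We need one in which the order grows polynomially.

\begin{lemma}[Concatenation]\label{concat}
Let $\sigma,\sigma'$ be independent and identically distributed in $[X]$. Let
$S,M'\leq X$ and $M\geq X^5$. For $0<\eta\leq1/2$ put
$\eta_*=\eta^{\exp(Cd^4)}$, and suppose that
\[
X^{-1}+\mathbb P\big(\gcd(\sigma,\sigma')\nmid S\big)\leq\eta_*^2.
\]
If $\E_\sigma[g]_{d,\sigma,M}\geq\eta$, then $[g]_{d^3,S,M'}\geq\eta_*$.
\end{lemma}

\begin{proof}
Let $\cV=(\sigma[M],\cV')$, where $\cV'$ has $r$ entries. Fix the first shift
$h$ and apply the Gowers--Cauchy--Schwarz inequality in the others. For any
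$\psi$ and $f$ this gives
\begin{equation}\label{face}
|\langle\psi,\cD_\cV f\rangle|^{2^r}\leq
\E_{\vh'}|\langle\Delta_{\vh'}f,G_{\vh'}\rangle|,\qquad
G_{\vh'}(x)=\E_h\Delta_{\vh'}\psi(x-h).
\end{equation}

Call a quantity \emph{large} if it is at least $\eta^{\exp(O(d^3))}$. The errors
below are $\exp(O(d^2))\eta_*^2$, and so are negligible. Put
$\psi_\sigma=\cD_{d,\sigma,M}g$ and $F=\E_\sigma\psi_\sigma$. Then
$\langle g,F\rangle\geq\eta$, so
$\E_\sigma\langle F,\psi_\sigma\rangle\geq\eta^2$. By Gowers--Cauchy--Schwarz,
$\E_\sigma[F]_{d,\sigma,M}$ is large.

We replace the $d$ entries $\sigma[M]$ in this expression one at a time. At each
stage write $[F]_\cV=\E_{\sigma'}\langle\psi_{\sigma'},\cD_\cV F\rangle$ and
apply \eqref{face}. The function $G_{\vh'}$ has order $d$ along
$\{\sigma'v:|v|\leq X^4\}$. It changes by $O(1/X)$ under the shifts $\sigma v$
with $|v|\leq X^4$. If $\gcd(\sigma,\sigma')\mid S$, then B\'ezout's identity and
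(O3) show that it has order $d$ along $S[X^2]$. By (O1) we may replace the entry
$\sigma[M]$ by $d$ copies of $S[X^2]$, raising the lower bound to the power
$\exp(O(d^2))$. After $d$ stages, $[F]_{d^2,S,X^2}$ is large.

Put $\psi=\cD_{d^2,S,X^2}F$. We have shown that
$\E_\sigma\langle\psi,\cD_{d,\sigma,M}g\rangle$ is large. Apply \eqref{face} with
this $\psi$ and with $f=g$. Now $G_{\vh'}$ has order $d^2$ along $S[M']$. Hence
\[
\E_\vh\E_\sigma[\Delta_\vh g]_{d-1,\sigma,M}
\]
is large, where $\vh$ consists of $d^2$ differences from $S[M']$. Repeat the
argument with $d-1$ in place of $d$, for each $\vh$ which attains half this mean,
and so on. In $d$ rounds we introduce at most $d^3$ copies of $S[M']$ and raise
$\eta$ to the power $\exp(O(d^4))$.
\end{proof}

By a \emph{multilinear} polynomial we mean an integer polynomial of degree at
most one in each variable.

\begin{lemma}[Multilinear von Neumann]\label{multi}
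Let $m\geq1$ and $r\geq\max(2,k)$ be integers, and put
\[
D=r^{4^m},\qquad T=\lceil\exp_2(CD)\rceil,\qquad\Gamma=T^{m+3}.
\]
There is a $k$th power $W\leq e^\Gamma$, depending only on $k,m,r$, such that the
following holds for every integer $M\geq W$. Let $q_1,\dots,q_m$ be independent,
with $q_a$ uniform in $[Q_a]$, where $Q_a=M^{\Gamma^{2a-1}}$. Let $\Omega$ be a
non-empty set of at most $r$ multilinear polynomials, with zero constant term and
with coefficients of modulus less than $r/4$. If
\[
\Big|\E_{x,\vq}\prod_{\lambda\in\Omega}f(x+\lambda(\vq))\Big|\geq e^{-r},
\]
then $[f]_{D,W,M}\geq1/T$.
\end{lemma}

\begin{proof}
Translate so that $0\in\Omega$. Let $\cL_a$ be the set of multilinear polynomials
in $q_1,\dots,q_a$ with coefficients of modulus less than $r/2$. Then
$|\cL_a|\leq D$ and $\Omega\subset\cL_m$. For $0\leq a\leq m$ put
\begin{gather*}
\Pi_a=T!\prod_{\lambda\in\cL_a,\ \lambda(\vq)\neq0}|\lambda(\vq)|,\qquad
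S_a=\Pi_a^{kT^{m-a}},\qquad M_a=M^{\Gamma^{2a}},\\
d_a=r^{4^{m-a}},\qquad
f_a(x)=\prod_{\lambda\in\Omega\cap\cL_a}f(x+\lambda(\vq)).
\end{gather*}
Take $W=S_0$. Then $T!\leq W\leq e^\Gamma$ and $S_a\leq M_a$. We show that
\begin{equation}\label{ind}
\E_\vq[f_a]_{d_a,S_a,M_a}\geq\eta_a,\qquad\text{where}\quad
\eta_m=e^{-r2^r},\quad\eta_{a-1}=\eta_a^{\exp(O(d_{a-1}))}.
\end{equation}
Since $\sum_ad_a\leq2D$, a large enough $C$ makes every $\eta_a$ exceed
$T^{-1/10}$. As $f_0=f$, the case $a=0$ proves the lemma. The case $a=m$ follows
from Cauchy--Schwarz.

Assume \eqref{ind} for some $a\geq1$. Fix $q_1,\dots,q_{a-1}$ so that the mean
over $q=q_a$ is at least $\eta_a/2$ and no non-zero member of $\cL_{a-1}$
vanishes. Such choices have probability at least
$\eta_a/2-mD/M\geq\eta_a/4$. We have
\[
[f_a]_{d_a,S_a,M_a}=\E_x\,f_{a-1}(x)\psi_q(x)\prod_{i\leq s}g_i(x+b_iq).
\]
Here $\psi_q=\cD_{d_a,S_a,M_a}f_a$, $s\leq r$, the $g_i$ are translates of $f$,
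and each $b_i$ is a non-zero divisor of $S_{a-1}$.

Let $z_i$ be uniform in $(S_{a-1}/b_i)[M_{a-1}]$, and substitute
\[
q\mapsto q+\sum_iz_i,\qquad x\mapsto x-\sum_ib_iz_i.
\]
The error is $O(rM_{a-1}^2/Q_a)$, and the factor $g_i$ is now free of $z_i$.
Cauchy--Schwarz in each $z_i$ gives
\begin{equation}\label{aftercs}
\E_{\mathbf z,\mathbf z'}\E_q\,
|\langle\Delta_\vh f_{a-1},\widetilde\psi_q\rangle|\geq(\eta_a/4)^{2^r},
\qquad h_i=b_i(z_i-z_i').
\end{equation}
The function $\widetilde\psi_q$ is a product of $2^s$ translates of functions
$\psi_{q+w}$. The $w$ are the sums formed by choosing $z_i$ or $z_i'$ for each
$i$. Let $\sigma(q)$ be the product of the corresponding moduli $S_a(q+w)$. Then
$\sigma(q)\leq X:=Q_a^{T^{m+2}}$, while $M_a=X^T$. By (O2), $\widetilde\psi_q$
has order $d_a$ along $\sigma(q)[X^5]$, with negligible error. So (O1) and
\eqref{aftercs} give
\begin{equation}\label{modq}
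\E_{\mathbf z,\mathbf z'}\E_q[\Delta_\vh f_{a-1}]_{d_a,\sigma(q),X^5}
\geq\eta_a^{\exp(O(d_a))}.
\end{equation}

We next check the divisibility hypothesis of Lemma \ref{concat}, for fixed
$\mathbf z,\mathbf z'$. Extract the content from each linear factor of
$\sigma(q)$. Except at the at most $2^rD$ zeros of these factors,
\[
\sigma(q)=\Big(u\prod_i|\pi_i(q)|\Big)^{kT^{m-a}}.
\]
Here $u$ is a fixed product of at most $2^r(D+1)$ divisors of $\Pi_{a-1}$. The
$\pi_i$ are at most $2^rD$ primitive linear polynomials, with values at most
$Q_a^{3/2}$ in modulus. If $q'$ is an independent copy of $q$, then
\[
\mathbb P\big(\gcd(\pi_i(q),\pi_j(q'))>T\big)
\ll Q_a^{-1}+\sum_{T<v\leq Q_a^{3/2}}(v^{-1}+Q_a^{-1})^2\ll T^{-1}.
\]
So with probability at least $1-T^{-1/2}$ all these greatest common divisors
divide $T!$. In that case $\gcd(\sigma(q),\sigma(q'))$ divides
$(u\,T!^{4^rD^2})^{kT^{m-a}}$, which divides $S_{a-1}$.

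Apply Lemma \ref{concat}, with $S=S_{a-1}$ and $M'=M_{a-1}$, to each
$\mathbf z,\mathbf z'$ which attains half the bound in \eqref{modq}. The $h_i$
are differences from $S_{a-1}[M_{a-1}]$, so averaging gives
\[
[f_{a-1}]_{d_a^3+s,\,S_{a-1},\,M_{a-1}}\geq\eta_a^{\exp(O(d_a^4))}.
\]
Since $d_a^3+s\leq d_a^4=d_{a-1}$, this completes the induction.
\end{proof}

\begin{corollary}[Uniform von Neumann theorem]\label{gvn}
Let $\ell\geq\max(C,k)$ be an integer and put $m=\ell^{(5k)^k}$. There are
integers $D,\Theta$ and a $k$th power $W$, satisfying
\[
e^\ell\leq D\leq\exp_2(2m),\qquad\exp_2(2D)\leq\Theta\leq\exp_2(O(D)),\qquad
W\leq e^\Theta,
\]
with the following property. Let $M\geq W$, and let $c_0=0,c_1,\dots,c_n$ be
distinct integers of modulus at most $e^\ell$. If $F:\Z/N\Z\to[0,1]$ and
$\beta\in[0,1]$ satisfy $[F-\beta]_{D,W,M}\leq1/\Theta$, then
\[
\Big|\E_x\E_{y\in[M^\Theta]}\prod_{i=0}^nF(x+c_iy^k)-\beta^{n+1}\Big|
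\leq e^{-\ell}.
\]
\end{corollary}

\begin{proof}
Take the parameters of Lemma \ref{multi} with $r=\lceil\exp(m^{k+2})\rceil$, and
put $\Theta=\Gamma^{2m}$. The stated bounds hold, and so does \eqref{smallq} with
$Y=M^\Theta$.

If the conclusion fails, then $\{c_iy^k\}\subset\cB_k(\ell)$ has deviation at
least $e^{-\ell}$. Applying Lemma \ref{step} $k$ times gives
$\Omega\subset\cB_0(m)$ with $\dev\Omega\geq e^{-m}$. The members of $\Omega$ are
multilinear in $\vq$, with zero constant term and with coefficients at most
$k!e^m<r/4$. Expand the probability of each value of $X_\Omega$ in the centred
bits $X_\lambda-\beta$. This gives a non-empty $\Omega'\subset\Omega$ with
\[
\Big|\E_{x,\vq}\prod_{\lambda\in\Omega'}(F-\beta)(x+\lambda(\vq))\Big|
\geq4^{-|\Omega|}e^{-m}\geq e^{-r}.
\]
Lemma \ref{multi} now contradicts the hypothesis.
\end{proof}

\section{Linearising the spectrum}\label{spectrum}

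We begin with Schmidt's recurrence theorem \cite{Sch}. We follow the proof in
\cite[Appendix A]{GT09}, recording the dependence on the degree.

\begin{lemma}[Simultaneous recurrence]\label{schmidt}
Given $\theta_1,\dots,\theta_K\in\T$ and integers $p\geq1$, $J\geq2$, there is
$1\leq q\leq J^{K^3\exp(Cp)}$ with $\|q^p\theta_i\|\leq J^{-3}$ for all $i$.
\end{lemma}

\begin{proof}
We use Weyl's inequality in the following form. If $\rho\leq1/2$ and
$|\E_{q\in[Q]}e(\beta q^p)|\geq\rho$, then some $1\leq u\leq\rho^{-\exp(O(p))}$
has $\|u\beta\|\leq\rho^{-\exp(O(p))}Q^{-p}$. The usual proof consists of $p-1$
differencing steps followed by $p-1$ applications of Vinogradov's lemma
\cite[Lemma 3.2]{GT12}. Each costs an absolute power, which gives the stated
dependence on $p$.

Let $R=(CKJ)^6$ and $X=\lceil R^{K\exp(Cp)}\rceil$. We prove the following by
induction on $r$. Suppose that $\Lambda\leq R\Z^K$ has rank $r$ and covolume at
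most $R^{2K-r}$, and that $\alpha$ lies in its real span. Then some $q\in[X^r]$
has
\[
\dist(q^p\alpha,\Lambda)\leq\sqrt R+r.
\]
Taking $\Lambda=R\Z^K$ and $\alpha=R\boldsymbol\theta$ then proves the lemma. The
case $r=0$ is trivial.

Suppose that all the distances exceed $\sqrt R$. Poisson summation gives
\[
\det\Lambda\sum_{v\in\Lambda}e^{-\pi|x-v|^2}
=\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2}e(\xi\cdot x).
\]
The sum $\sum_ve^{-\pi|x-v|^2/2}$ is greatest at $x=0$, where it is at most $2$.
So at $x=q^p\alpha$ the left side is at most $2R^{2K}e^{-\pi R/2}<1/4$. On the
right, the total weight is at most $2R^{2K}$. A second use of Poisson summation
bounds the terms with $|\xi|>\sqrt R$ by $2^{K+1}R^{2K}e^{-\pi R/2}<1/4$. Hence
some $\xi\neq0$ with $|\xi|\leq\sqrt R$ has
\[
\big|\E_{q\in[X^r]}e(q^p\xi\cdot\alpha)\big|\geq R^{-3K}.
\]

Let $\xi_0$ be the primitive vector dividing $\xi$, and put
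$\Lambda'=\Lambda\cap\xi^\perp$. Then $\det\Lambda'=|\xi_0|\det\Lambda$, so
$|\xi_0|\geq R^{-2K}$ and $\det\Lambda'\leq R^{2K-r+1}$. Weyl's inequality gives
$u\leq X^{1/2}$ with $\|u\xi_0\cdot\alpha\|\leq X^{1/4-rp}$. Since $\xi_0$ is
primitive, $u^p\alpha$ lies within $X^{-(r-1)p}$ of $\alpha'+\Lambda$ for some
$\alpha'$ in the span of $\Lambda'$. Apply the induction hypothesis to $\alpha'$,
and multiply the resulting integer by $u$.
\end{proof}

Let $\cA_d$ be the class of functions $\Z^d\to\mathbb C$ whose restriction to
every axis-parallel line is a finite sum $\sum_ja_je(\xi_jh)$ with
$\sum_j|a_j|\leq1$. For $d=0$ we take the constants of modulus at most $1$. These
classes are closed under products, conjugation, averages, fixing a variable, and
substitutions $\vh\mapsto\mathbf a+q\vh$.

\begin{definition}[Spectral family]
A \emph{spectral family} on $\Z^d$ is a function $\mu:\Z^d\times G\to[0,1]$,
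where $G$ is a finite subgroup of $\T$, such that
\[
\vh\mapsto\sum_{\theta\in G}\mu(\vh,\theta)e(m\theta)
\]
lies in $\cA_d$ for every $m\in\Z$. We call $\theta$ an \emph{$\eta$-atom} at
$\vh$ if $\mu(\vh,\theta)\geq\eta$.
\end{definition}

Taking $m=0$ shows that there are at most $1/\eta$ such atoms at each point.

The basic example comes from a function $\Psi\in\cA_{d+1}$. Its \emph{spectrum}
on $[M]$ is
\[
\mu(\vh,\theta)=\big|\E_{x\in[M]}\Psi(\vh,x)e(-\theta x)\big|^2
\qquad(\theta\in M^{-1}\Z/\Z).
\]
This is a spectral family, because its transform at $m$ is the average over $x$
of $\Psi(\vh,x')\overline{\Psi(\vh,x)}$, where $x'\in[M]$ is congruent to $x+m$.
We also have $\sum_\theta\mu(\vh,\theta)^{3/4}\ll1$. This is clear for a single
exponential, and follows in general by convexity. Suppose now that
$\|t\theta\|\leq\rho$ for every $\eta$-atom at $\vh$. Then Parseval's identity
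gives
\begin{equation}\label{ap}
\E_{x\in[M]}|\Psi(\vh,x+t)-\Psi(\vh,x)|^2\ll\rho^2+\eta^{1/4}+|t|/M.
\end{equation}

A \emph{cutoff} is a function $\chi:\Z\times G\to[0,1]$ of the form
$\sum_ja_je(m_j\theta+\xi_jh)$ with $\sum_j|a_j|\leq1$.

\begin{lemma}[Atoms lie on lines]\label{lines}
Given $G$ and $0<\eta\leq1/2$, there are $\eta'=\eta^{O(1)}$ and random cutoffs
$\chi_1,\dots,\chi_R$, where $R=\lceil\eta'^{-2}\rceil$, with the following
property. Let $\mu:\Z\times G\to[0,1]$ be a spectral family, let $M\geq1/\eta'$,
and put $w_a(h)=\sum_\theta\mu(h,\theta)\chi_a(h,\theta)$. Then the next
statement holds with probability at least $1-\eta$.

Whenever positive integers $t,K$ satisfy $tK\leq\eta'M$ and
\begin{equation}\label{period}
\E_{h\in[M]}|w_a(h+jt)-w_a(h)|\leq\eta'\qquad(a\leq R,\ |j|\leq20K),
\end{equation}
all but $\eta M$ of the pairs $(h,\theta)\in[M]\times G$ with
$\mu(h,\theta)\geq\eta$ have a slope $\lambda\in G$ such that
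\[
\mu(h+jt,\theta+j\lambda)\geq\eta'
\]
for all but $K/10$ of the integers $|j|\leq K$.
\end{lemma}

\begin{proof}
Choose the least $s$ for which $\eps:=(8/9)^s\leq\eta^{13}/C$. Put $Z=(9/128)^s$
and $\eta'=\eps Z$. Let the $\chi_a$ be independent copies of
\[
\chi(h,\theta)=\prod_{i\leq s}\frac{1+\cos2\pi(m_i\theta+\xi_ih+\zeta_i)}2,
\]
where $m_i\in[|G|]$ and $\xi_i,\zeta_i\in\T$ are independent and uniform.

Consider tuples $(h_i,\theta_i)_{i\leq4}$ with $h_i\in[M]$ and
$h_1+h_2=h_3+h_4$. Call such a tuple \emph{respected} if
$\theta_1+\theta_2=\theta_3+\theta_4$, and \emph{sound} if in addition
$\mu(h_1,\theta_1)\geq\eta'$. Let $\pi$ be the measure
$M^{-3}\prod_i\mu(h_i,\theta_i)$ on respected tuples. Let $\pi_\chi$ be the
measure $Z^{-1}M^{-3}\prod_i(\mu\chi)(h_i,\theta_i)$ on all tuples, and let
$\bar\pi$ be the average of the $\pi_{\chi_a}$.

If the $h_i$ are distinct, then expanding the cosines shows that
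$\E\prod_i\chi(h_i,\theta_i)$ equals $Z$ for a respected tuple and $\eps Z$
otherwise. Hence $\E\pi_\chi$ is within $O(\eps)$ of $\pi$ in total variation.
The unsound tuples have $\pi$-measure at most $\eta'$, since the other entries
determine $\theta_1$. The marginal of $\pi_\chi$ on $(h_1,\theta_1)$ is at most
$\mu/(ZM)$. So, by a variance estimate, the marginal of $\bar\pi$ is at expected
distance at most $Z^{-1}R^{-1/2}\leq\eps$ from its mean. Markov's inequality
shows that with probability at least $1-\eta$:
\begin{enumerate}
\item[(i)] the unsound tuples have $\bar\pi$-measure $O(\eps/\eta)$;
\item[(ii)] the marginals of $\bar\pi$ and $\pi$ on $(h_1,\theta_1)$ differ by
$O(\eps/\eta)$.
\end{enumerate}
Assume (i), (ii) and \eqref{period}.

Given a tuple from $\pi_{\chi_a}$, put $\theta_i(0)=\theta_i$. For
$0<|j|\leq20K$, choose $\theta_i(j)$ independently with probabilities
proportional to $(\mu\chi_a)(h_i+jt,\cdot)$, choosing arbitrarily if these
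vanish. Suppose that $j_1+j_2=j_3+j_4$. By \eqref{period}, the distribution of
$(h_i+j_it,\theta_i(j_i))_{i\leq4}$ differs from $\pi_{\chi_a}$ by
$O(\eta'/Z)=O(\eps)$. By (i), after averaging over $a$, this shifted tuple is
unsound on a set of measure $O(\eps/\eta)$.

Put $\phi(j)=\theta_1(j)-\theta_1$. If the four shifts
\[
(0,0,0,0),\quad(u,0,u,0),\quad(v,0,0,v),\quad(u+v,0,u,v)
\]
all give sound tuples, then
\begin{equation}\label{additive}
\phi(u+v)=\phi(u)+\phi(v),\qquad\mu(h_1+ut,\theta_1(u))\geq\eta'.
\end{equation}
Fix a small absolute constant $c>0$. Outside a set of measure $O(\eps/\eta)$,
\eqref{additive} holds for all but a proportion $c$ of the pairs with
$|u|,|v|\leq10K$.

We now use the linearity test of \cite{BLR}. For each $|j|\leq K$, we have
$\phi(u+j)-\phi(u)=\phi(v+j)-\phi(v)$ for all but a proportion $O(c)$ of
$|u|,|v|\leq5K$. So this difference takes a single value $\lambda_j$ for all but
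a proportion $O(c)$ of $u$. It follows that $\lambda_{j+1}=\lambda_j+\lambda_1$,
whence $\lambda_j=j\lambda_1$. By \eqref{additive} again, $\phi(j)=j\lambda_1$
for all but $O(cK)$ values of $j$. Thus $(h_1,\theta_1)$ has the required slope.

Let $S$ be the set of pairs $(h,\theta)\in[M]\times G$ with
$\mu(h,\theta)\geq\eta$ which have no such slope. By (ii), the tuples with
$(h_1,\theta_1)\in S$ have $\pi$-measure $O(\eps/\eta)$. Put
$\nu_m(h)=\sum_\theta(\mu1_S)(h,\theta)e(m\theta)$. Parseval's identity and the
definition of a spectral family give
\[
\eta^2|S|\leq\sum_S\mu^2\leq
\E_{m\in[|G|]}\sup_\xi\Big|\sum_h\nu_m(h)e(\xi h)\Big|.
\]
By Cauchy--Schwarz, the fourth power of the right side is at most
\[
2M\,\E_m\sum_{h_1+h_2=h_3+h_4}\nu_m(h_1)\nu_m(h_2)
\overline{\nu_m(h_3)\nu_m(h_4)}=2M^4\pi(S^4)\ll M^4\eps/\eta.
\]
Our choice of $\eps$ gives $|S|\leq\eta M$.
\end{proof}

A \emph{tile} of side $J$ and difference $q$ is a set $\mathbf a+q[J]^d$, where
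$q$ is a positive $k$th power. When $d=0$ a tile is a point, together with a
choice of $q$.

\begin{proposition}[Annihilating a spectral family]\label{annihilate}
Let $d\geq0$, $p\geq1$ and $J\geq2$ be integers, let $0<\eta\leq1/2$, and put
\[
B=B(d,p,\eta)=\big\lceil(2^{kp}/\eta)^{C^{d+1}}\big\rceil.
\]
Let $\mu$ be a spectral family on $\Z^d$ and let $M\geq J^{2B}$. Then there are
disjoint tiles in $[M]^d$, of side $J$ and with differences at most $J^B$, such
that all but $\eta M^d$ points $\vh\in[M]^d$ have the following property. The
point $\vh$ lies in a tile, and the difference $q$ of this tile satisfies
$\|q^p\theta\|\leq J^{-3}$ for every $\eta$-atom $\theta$ at $\vh$.
\end{proposition}

\begin{proof}
For $d=0$ apply Lemma \ref{schmidt} with degree $kp$. Let $d\geq1$, and write
points as $(\vh,h)\in\Z^{d-1}\times\Z$. Take $\eta'$ and $R$ from Lemma
\ref{lines}, applied with $\eta/4$. Let $\eta''=\eta^{C_0}$ for a large absolute
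constant $C_0$, chosen before $C$. Put
\[
B'=B(d-1,p+1,\eta''),\qquad J_2=J^{4pB'},\qquad J_1=J_2^{2B'}.
\]
We use the induction hypothesis three times, always with threshold $\eta''$.
Each use supplies tiles in the variable $\vh$. We extend them to $d$ dimensions
by cutting the last coordinate into progressions of the same difference and
length. The part left over has relative size at most $\eta''$.

\emph{Step 1: finding lines.} Choose cutoffs for which the statement in Lemma
\ref{lines} holds for all but a proportion $\eta/4$ of $\vh\in[M]^{d-1}$. The
functions
\[
w_a(\vh,h)=\sum_\theta\mu(\vh,h,\theta)\chi_a(h,\theta)
\]
lie in $\cA_d$. Apply the induction hypothesis to the average of their spectra on
$[M]$, with power $1$ and side $J_1$. Outside the exceptional set, the difference
$t$ of the tile containing $\vh$ satisfies $\|t\xi\|\leq J_1^{-3}$ for every
$R\eta''$-atom $\xi$ of each spectrum. By \eqref{ap}, condition \eqref{period}
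holds with $K=J_1$.

Work in one of the resulting $d$-dimensional tiles, rescaled to $[J_1]^d$, and
call its last coordinate $j$. Say that $(\theta_0,\lambda)$ is a \emph{full line}
over $\vh$ if $\theta_0+j\lambda$ is an $\eta'$-atom at $(\vh,j)$ for at least
$0.9J_1$ values of $j\in[J_1]$. By Lemma \ref{lines}, at all but a proportion
$\eta/2+2\eta''$ of the original points, every $\eta$-atom lies on a full line.

For integers $u,v$, push $\mu(\vh,j,\cdot)\otimes\mu(\vh,j+1,\cdot)$ forward
under
\[
(\theta,\theta')\mapsto u\big(\theta-j(\theta'-\theta)\big)+v(\theta'-\theta),
\]
and average over $j\in[J_1]$. The result $\mu_{u,v}$ is a spectral family on
$\Z^{d-1}$, since its transforms are averages of products of transforms of $\mu$.
A full line contains at least $J_1/2$ pairs of consecutive atoms. Hence
$u\theta_0+v\lambda$ is an $\eta'^2/2$-atom of $\mu_{u,v}$ for every full line.

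\emph{Step 2: slopes.} Apply the induction hypothesis to $\mu_{0,t^p}$, with
power $p+1$ and side $J_2$. Outside the exceptional set, the new difference $q'$
satisfies
\[
\|q'^{\,p+1}t^p\lambda\|\leq J_2^{-3}
\]
for every full line.

\emph{Step 3: intercepts.} In a tile from Step 2, the last coordinate takes the
values $j_1+q'i$ with $0\leq i<J_2$. Put $u=(tq')^p$. Apply the induction
hypothesis to the restriction of $\mu_{u,uj_1}$, with power $p$ and side $J^2$.
Outside the exceptional set, the new difference $q''\leq J^{2B'}$ satisfies
\[
\big\|(tq'q'')^p\big(\theta_0+(j_1+q'i)\lambda\big)\big\|
\leq J^{-6}+q''^{\,p}J_2^{-2}\leq J^{-3}
\]
for every full line.

Finally, cut the tiles into tiles of side $J$. The exceptional proportion is at
most $\eta/2+6\eta''\leq\eta$. The differences $tq'q''$ are $k$th powers, and are
at most $J_1^{2B'}=J^{16pB'^3}$. If $C$ is large in terms of $C_0$, then
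$16pB'^3\leq B$.
\end{proof}

\section{Dual functions are locally constant}\label{inverse}

\begin{definition}[Weighted dual function]
A \emph{weighted dual function} of order $d$ and scale $M$ is a function
\[
x\mapsto\E_{\vh\in[M]^d}\,\Psi(\vh)
\prod_{\omega\in\{0,1\}^d\setminus\{0\}}f_\omega(x+\omega\cdot\vh)
\]
on $\Z$, where $\Psi\in\cA_d$ and $|f_\omega|\leq1$.
\end{definition}

\begin{theorem}[Simultaneous local inverse theorem]\label{dual}
Let $0<\eps\leq1/2$, $J\geq2$ and $M\geq J^B$, where
$B=\lceil(2^kR/\eps)^{C^{d+1}}\rceil$. Let $\psi_1,\dots,\psi_R$ be weighted dual
functions of order $d$ and scale $M$, and let $I$ be an interval of length at
least $M$. Then $I$ contains disjoint $k$th power progressions of length $J$ with
the following property. Each $\psi_a$ is within $\eps$ in $L^1(I)$ of a
$1$-bounded function which is constant on each progression and zero elsewhere.
\end{theorem}

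\begin{proof}
For $d=0$ the functions are constant, and we cut $I$ into intervals. Let
$d\geq1$. Put $\kappa=\eps/(C_0R)$ for a large absolute constant $C_0$, and put
$T=\lceil\kappa^{-2}\rceil$. Let $B'$ be the exponent of the theorem for order
$d-1$, with $RT$ functions and error $\eps/3$. Let $B''=B(d-1,1,\kappa^8/(RT))$
be the exponent of Proposition \ref{annihilate}. Set $J'=J^{B'}$ and
$M'=J'^{\,2B''}$. For large $C$ we have $M\geq M'^2$ and $d/J'\leq\kappa$.

Choose $\mathbf k_1,\dots,\mathbf k_T$ independently and uniformly in $[M]^d$.
For $\vh\in[M']^d$, define $\psi_a^\vh$ by replacing the average over $[M]^d$ in
$\psi_a$ with the average over the $T$ points $\mathbf k_b+\vh$. Its expected
$L^1(I)$ distance from $\psi_a$ is $O(T^{-1/2}+dM'/M)$. We may therefore fix the
$\mathbf k_b$ so that
\[
\E_{\vh\in[M']^d}\sum_a\|\psi_a-\psi_a^\vh\|_{L^1(I)}\ll R\kappa.
\]

Write $\Psi_a$ for the weight in $\psi_a$. Apply Proposition \ref{annihilate},
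with side $J'$, to the average of the spectra on $[M']$ of the $RT$ functions
$\Psi_a(\mathbf k_b+\cdot)$. Choose a tile $\mathbf a+q[J']^{d-1}$ and a point
$h\in[M']$ at random. For uniform $\vu\in[J']^{d-1}$ and $v\in[J'^2]$, the law of
$(\mathbf a+q\vu,h+qv)$ is within $O(\kappa)$ of the uniform law on $[M']^d$. By
\eqref{ap}, replacing $h+qv$ with $h$ in any one of the weights costs $O(\kappa)$
on average.

We can thus fix one tile and one $h$ so that each $\psi_a$ is within
$O(R\kappa)\leq\eps/3$ of an average of $T$ functions of the form
\begin{equation}\label{reduced}
x\mapsto\E_{\vu,v}\,\Psi'(\vu)
\prod_{\omega\neq0}f'_\omega\big(x+q\,\omega\cdot(\vu,v)\big),
\qquad\Psi'\in\cA_{d-1}.
\end{equation}

Cut $I$ into progressions $x_0+q[J']$, leaving a proportion $O(\kappa)$. On one
of these write $x=x_0+qi$ and $g_\omega(i)=f'_\omega(x_0+qi)$. The factors of
\eqref{reduced} with $\omega_d=1$ contribute
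\[
\E_{v\in[J'^2]}\prod_{\omega'\in\{0,1\}^{d-1}}
g_{(\omega',1)}(i+v+\omega'\cdot\vu).
\]
Replace each $g_{(\omega',1)}$ by the periodic extension of its restriction to
$[J'^2]$, with error $O(d/J')$. The expression is then independent of $i$. In
each coordinate of $\vu$ it is a cyclic correlation of two $1$-bounded functions,
so it lies in $\cA_{d-1}$ by Parseval's identity. Absorb it into $\Psi'$.

As a function of $i$, \eqref{reduced} is therefore within $O(\kappa)$ of a
weighted dual function of order $d-1$ and scale $J'$. To finish, apply the
induction hypothesis to these $RT$ functions on each progression $x_0+q[J']$.
\end{proof}

From now on we identify $[N]$ with $\Z/N\Z$. The next deduction is the minimax
argument of \cite{G10,RTTV}.

\begin{corollary}[Bounded model]\label{model}
Let $d\geq1$, $0<\eta\leq1/2$ and $\beta\in[0,1]$. Let $W$ be a $k$th power.
Suppose that $J\geq2$ and $J^B\leq M\leq N/W$, where
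$B=\lceil(2^k/\eta)^{C^d}\rceil$. If $A$ has density at most $\beta$ on every
$k$th power progression of length $J$ in $[N]$, then some $g:\Z/N\Z\to[0,\beta]$
satisfies
\[
[1_A-g]_{d,W,M}\leq\eta.
\]
\end{corollary}

\begin{proof}
Let $\mathcal K$ be the convex hull of the functions
\[
x\mapsto\E_{\vh\in[M]^d}\prod_{\omega\neq0}f_\omega(x+W\omega\cdot\vh),
\qquad f_\omega:\Z/N\Z\to[-1,1].
\]
By sampling, each $\psi\in\mathcal K$ is within $\eta/4$ in $L^1$ of an average
of $O(\eta^{-2})$ such functions. Apply Theorem \ref{dual} on each residue class
modulo $W$ in $[N]$. Then $\psi$ is within $\eta/2$ of a real function $\psi'$
which is constant on disjoint $k$th power progressions of length $J$ and zero
elsewhere. Hence
\[
\langle1_A,\psi\rangle\leq\beta\,\E\max(\psi',0)+\eta/2
\leq\langle\beta1_{\psi>0},\psi\rangle+\eta.
\]
By the minimax theorem, a single $g$ with values in $[0,\beta]$ satisfies
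$\langle1_A-g,\psi\rangle\leq\eta$ for every $\psi\in\mathcal K$. Take
$\psi=\cD_{d,W,M}(1_A-g)$.
\end{proof}

\section{The density increment and its iteration}\label{iteration}

Deleting repetitions, we may assume that $c_0=0,c_1,\dots,c_n$ are distinct. Put
\[
\gamma=\frac{(\delta/2)^{n+1}}{4(n+1)},\qquad
\ell=\lceil Ckn\log(2H/\delta)\rceil,
\]
so that $e^{-\ell}\leq\gamma$ and $H\leq e^\ell$. Take $m,D,\Theta,W$ from
Corollary \ref{gvn}, and let $L=\exp_2(CD)$ with $C$ sufficiently large.

\begin{lemma}[Density increment]\label{increment}
Suppose that $A\subset[N]$ has density $\alpha\geq\delta$ and lacks
\eqref{config}. If $\log N\geq L^2$, then $A$ has density greater than
$\alpha+\gamma$ on a $k$th power progression of length at least $N^{1/L}$.
\end{lemma}

\begin{proof}
Put $J=\lceil N^{1/L}\rceil$ and $M=J^B$, where $B$ comes from Corollary
\ref{model} with $d=D$ and $\eta=1/\Theta$. Both $B$ and $\Theta$ are
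$\exp_2(O(D))$. Our choice of $L$ therefore ensures that $W\leq M\leq N/W$ and
$HM^{k\Theta}\leq\sqrt N$.

Suppose that the conclusion fails. With $\beta=\min(1,\alpha+\gamma)$, Corollary
\ref{model} gives a function $g$ with values in $[0,\beta]$ and
$[1_A-g]_{D,W,M}\leq1/\Theta$. Let $F=(1_A+\beta-g)/2$. Applying Corollary
\ref{gvn} to $F$ and $\beta/2$ yields
\[
\E_x\E_{y\in[M^\Theta]}\prod_{i=0}^nF(x+c_iy^k)\geq(\delta/2)^{n+1}-\gamma.
\]
On the other hand, $|\E(1_A-g)|\leq\Theta^{-1/2^D}\leq\gamma$. So the
non-negative function $F-\frac121_A$ has mean at most $\gamma$. Only
configurations which wrap around $\Z/N\Z$ can lie in $A$. The left side is
therefore at most $(n+1)\gamma+2N^{-1/2}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Rescaling a $k$th power progression to an interval preserves the absence of
\eqref{config}. We may therefore iterate Lemma \ref{increment}. Since density
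cannot exceed $1$, the length must fall below $\exp(L^2)$ within $1/\gamma$
steps. Hence $\log N\leq L^{2+1/\gamma}$. As $1/\gamma\leq D\leq\exp_2(2m)$, we
obtain
\[
\log\log N\leq e^{O(D)}\leq\exp_3(3m).
\]
Finally, $3m=3\ell^{(5k)^k}\leq(2n\log(2H/\delta))^{(Ck)^k}$ after increasing
$C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Here $k=1$. Write $\Lambda(f_0,\dots,f_n)$ for the average of $\prod_if_i(x+iy)$
over $x\in\Z/N\Z$ and $1\leq y\leq\sqrt N$. Fix $j$. For $i\neq j$ let $z_i$ be
uniform in $(n!/(j-i))[M]$, and substitute $y\mapsto y+\sum z_i$ and
$x\mapsto x-\sum iz_i$. For $1$-bounded real functions, Cauchy--Schwarz gives
\begin{equation}\label{lingvn}
|\Lambda(f_0,\dots,f_n)|\leq[f_j]_{n,n!,M}^{1/2^n}+O(n\cdot n!\,M/\sqrt N).
\end{equation}

Let $A$ be progression-free, with density $\alpha\geq\delta$. Put
\[
\eta=\Big(\frac{\delta^{n+1}}{20(n+1)}\Big)^{2^n},\qquad
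\beta=\min\Big(1,\ \alpha+\frac{\alpha}{5(n+1)}\Big),\qquad
L'=(2/\delta)^{C^n}.
\]
Suppose that $\log N\geq L'^2$, and that $A$ has density at most $\beta$ on all
progressions of length $J=\lceil N^{1/L'}\rceil$. Corollary \ref{model} applies
with $d=n$, $W=n!$ and $M=J^B\leq N^{1/4}$. The resulting function $g$ has
$\E(\beta-g)\leq\beta/(4n+4)$, so
\[
\Lambda(g,\dots,g)\geq\beta^{n+1}-(n+1)\beta^n\,\E(\beta-g)
\geq\tfrac34\delta^{n+1}.
\]
By \eqref{lingvn}, $\Lambda(1_A,\dots,1_A)\geq\delta^{n+1}/2$. But this average
is $O(n/\sqrt N)$, since only progressions which wrap around contribute. This is
a contradiction.

So, while $\log N\geq L'^2$, we can multiply the density by $1+1/(5n+5)$ on
passing to a progression of length at least $N^{1/L'}$. This can happen only
$O(n\log(2/\delta))$ times. After increasing $C$ we conclude that
\[
\log\log N\leq C^n\log^2(2/\delta),
\]
which proves the theorem.
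\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AS} D.~Altman and M.~Sawhney, \emph{On polynomial progressions via
transference}, arXiv:2506.13010.
\bibitem{BL} V.~Bergelson and A.~Leibman, \emph{Polynomial extensions of van der
Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).
\bibitem{BLR} M.~Blum, M.~Luby and R.~Rubinfeld, \emph{Self-testing/correcting
with applications to numerical problems}, J. Comput. System Sci. 47 (1993).
\bibitem{Da} G.~Dahia, \emph{Szemer\'edi's theorem with random differences and
arithmetic Kakeya}, arXiv:2610.18859.
\bibitem{G01} W.~T.~Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom.
Funct. Anal. 11 (2001).
\bibitem{G10} W.~T.~Gowers, \emph{Decompositions, approximate structure,
transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. 42 (2010).
\bibitem{GR} B.~Green and I.~Z.~Ruzsa, \emph{On the arithmetic Kakeya conjecture
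of Katz and Tao}, Period. Math. Hungar. 78 (2019).
\bibitem{GT09} B.~Green and T.~Tao, \emph{New bounds for Szemer\'edi's theorem,
II: a new bound for $r_4(N)$}, in Analytic Number Theory, Cambridge Univ. Press,
2009.
\bibitem{GT12} B.~Green and T.~Tao, \emph{The quantitative behaviour of
polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{KT} J.~Katz and L.~Trevisan, \emph{On the efficiency of local decoding
procedures for error-correcting codes}, Proc. STOC 2000.
\bibitem{KMTT} B.~Krause, H.~Mousavi, T.~Tao and J.~Ter\"av\"ainen,
\emph{Quantitative bounds for sets lacking polynomial progressions with shifted
prime difference}, arXiv:2608.19525.
\bibitem{KKL} N.~Kravitz, B.~Kuca and J.~Leng, \emph{Quantitative concatenation
for polynomial box norms}, arXiv:2407.08636.
\bibitem{LSS} J.~Leng, A.~Sah and M.~Sawhney, \emph{Improved bounds for
Szemer\'edi's theorem}, arXiv:2402.17995.
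\bibitem{OAI} OpenAI, \emph{Quasipolynomial bounds for arithmetic progressions},
preprint (2026), github.com/openai/math.
\bibitem{Pel} S.~Peluse, \emph{Bounds for sets with no polynomial progressions},
Forum Math. Pi 8 (2020).
\bibitem{PP} S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the
nonlinear Roth theorem}, arXiv:1903.02592.
\bibitem{Pr} S.~Prendiville, \emph{Quantitative bounds in the polynomial
Szemer\'edi theorem: the homogeneous case}, Discrete Anal. 2017:5.
\bibitem{RTTV} O.~Reingold, L.~Trevisan, M.~Tulsiani and S.~Vadhan, \emph{Dense
subsets of pseudorandom sets}, Proc. FOCS 2008.
\bibitem{Sch} W.~M.~Schmidt, \emph{Small fractional parts of polynomials}, Amer.
Math. Soc., 1977.
\bibitem{Sh} S.~Shelah, \emph{A partition theorem}, Sci. Math. Jpn. 56 (2002).
\bibitem{Tao} T.~Tao, \emph{A quantitative ergodic theory proof of Szemer\'edi's
theorem}, Electron. J. Combin. 13 (2006).
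\bibitem{TZ} T.~Tao and T.~Ziegler, \emph{Concatenation theorems for
anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete
Anal. 2016:13.
\bibitem{Wa} M.~Walters, \emph{Combinatorial proofs of the polynomial van der
Waerden theorem and the polynomial Hales--Jewett theorem}, J. London Math. Soc.
61 (2000).
\end{thebibliography}

\end{document}
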